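# Absence of segregation for multi-species annihilating random walks in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random walks of $q$ species on $\mathbb Z^d$, in which particles of different species annihilate when they meet. For $q\ge3$ and $d\ge3$, it has been predicted that the species do not segregate and that the density decays like $1/t$. We prove this at every initial density when $d\ge4$, and when $d=3$ and $q$ exceeds an absolute constant. The remaining values of $q$ in dimension three are treated at low density. In all these cases each species has density asymptotic to $1/(2\gamma(q-1)t)$, where $\gamma$ is the escape probability of the walk, and the species are asymptotically independent and Poisson.

We also let a vertex-transitive graph prescribe which species react, and prove for $d\ge4$ the spectral criterion of Hilhorst, Washenberger and Täuber. In particular, in dimension four the system is well mixed if and only if this graph is not bipartite.

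## Introduction

Annihilating random walks are a basic test case for the rate equations of chemical kinetics. For one species in dimension $d\ge3$, duality with the voter model gives the density $1/(2\gamma t)$ and a Poisson limit [A81, BG80]. For two species, $A+B\to\emptyset$, Bramson and Lebowitz showed that the density has order $t^{-\min(d/4,1)}$ [BL91a]. Below dimension four, the fluctuations of the conserved difference separate the particles into single-species domains [BL91b]. Two species with unequal speeds are studied in [CRS18, JJLS23, BP26].

In 1986, ben-Avraham and Redner [BR86] introduced the *mutual annihilation model* $A_i+A_j\to\emptyset$, $1\le i<j\le q$, which interpolates between these two systems. It is predicted in [DHT02, HDWT04] that for $q\ge3$ and $d\ge2$ there is no segregation, and that the density decays as for one species. Hilhorst, Washenberger and Täuber [HWT04] extended the prediction to systems in which only some pairs of species react. If the normalised reaction matrix has least eigenvalue $-\lambda$, their segregation dimension is $4\lambda$.

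These predictions rest on linearised rate equations and simulations. The mutual annihilation model with $q\ge3$ has no conserved difference, no known dual and no evident monotonicity. The only rigorous information that we know of is the observation in [CRS18] that the proofs of site recurrence and of the lower bound $c/t$ extend to it.

We obtain the exact asymptotic density and the local structure in three situations. For $d\ge4$, we show that the system is well mixed exactly when $d>4\lambda$, at every initial density. For $d=3$, we show that the mutual annihilation model is well mixed at every initial density once $q$ is large. Finally, for $d=3$ and low density, we show that $\lambda<3/4$ is sufficient, which covers every $q\ge3$.

The proofs use the labelled construction and the tracers of [BL91a, CRS18], from which we also adapt the lower bound on the density. The pairing argument for the upper bound is in the spirit of [BL91a]. Combining variance estimates with an effective rate equation goes back to van den Berg and Kesten [BK00], and related kinetic limits are derived in [HR07].

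Two further ingredients deal with arbitrary initial densities. In dimension four, a tracer forgets its sign by going around an odd cycle of the reaction graph, which improves the borderline variance bound. In dimension three, we prove that correlations decay on the diffusive scale *relative to the current density*. As a consequence, the local density of a species exceeds its mean by at most a power of $\log q$, so that for large $q$ no species can dominate.

Section 1 contains the model, the results and the tracer coupling. Section 2 compares the particles with a reaction-diffusion system, and Section 3 collects the a priori estimates. The three theorems are proved in Sections 4, 5 and 6.

### Notation and conventions

Throughout, $d\ge3$. The rate one simple random walk has generator $\Delta$, kernel $p_t$, semigroup $P_t$ and escape probability $\gamma$. We set $\kappa=2\gamma$, so that $\kappa\int_0^\infty p_{2t}(0)\,dt=1$.

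- On $\mathbb R^q$, $|\cdot|$ is the $\ell^1$ norm and $\mathbf 1=(1,\dots,1)$. On $\mathbb Z^d$, $|\cdot|$ is the maximum norm.
- For a stationary random field $F$, $\|F\|_m$ is the $L^m$ norm of $|F(0)|$. The operator $P_t$ contracts this norm.
- Constants $c,C$ may depend on the parameters of the model. They are called *universal* if they depend only on $d$.

We use freely the following standard estimates (see [LL10]). For $t\ge1$, we have $p_t(x)\le Ct^{-d/2}e^{-|x|/\sqrt t}$, and $p_t(x)\ge c_Lt^{-d/2}$ if $|x|\le L\sqrt t$. A walk run for a time at most $t$ moves by $r$ or more with probability at most $Ce^{-r/\sqrt t}$. For $t'\ge t>0$,
$$\|p_{t'}(\cdot-x)-p_t\|_{\ell^1}\le C\big(|x|/\sqrt t+(t'-t)/t\big).$$
We also use the *range bound*: if two paths make $J$ and $J'$ jumps, at most $1+J+J'$ translates of one of them meet the other.

The Efron–Stein inequality [BLM13, Theorem 3.1] states that if $Z$ is a square-integrable function of independent variables $\omega_y$, and $Z_y$ does not depend on $\omega_y$, then $\operatorname{Var}Z\le\sum_y\mathbb E(Z-Z_y)^2$. Rosenthal's inequality [R70] states that for independent centred $\xi_y$ and $2\le m\le4$,
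$$\Big\|\sum\xi_y\Big\|_{L^m}\le C\Big(\sum\mathbb E\xi_y^2\Big)^{1/2}+C\Big(\sum\mathbb E|\xi_y|^m\Big)^{1/m}.$$

## 1. Multi-species annihilation: model and results

### 1.1 Definition

Let $H$ be a connected, loopless, vertex-transitive graph on the set of species $\{1,\dots,q\}$, with $q\ge2$. Denote by $k$ its degree, by $A$ its adjacency matrix, and by $-\lambda k$ the least eigenvalue of $A$. Then $0<\lambda\le1$, and $\lambda=1$ exactly when $H$ is bipartite. The mutual annihilation model is the complete graph, for which $k=q-1$ and $\lambda=1/(q-1)$.

Fix $\alpha\in(0,1]$. The sites of $\mathbb Z^d$ carry independent *data*. Site $x$ holds a particle with probability $\alpha$. This particle, labelled $x$, independently receives a uniform species, a uniform priority in $[0,1]$, and a *free path*, which is a rate one simple random walk from $x$.

A particle follows its free path while it is alive. When it jumps to a site containing live particles of species adjacent to its own, it is killed together with the one of highest priority among them. Thus live particles of adjacent species never share a site. For the complete graph, the priorities do not affect the law of the particle counts.

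Let $n_i(t,x)$ be the number of live particles of species $i$ at $x$ at time $t$, let $n=(n_i)_i$, and let $\mathcal F_t$ be the history up to time $t$. The density $\rho(t)=\mathbb E\,n_i(t,0)$ does not depend on $i$.

### 1.2 The well mixed regime

We call the system *well mixed* if, for every $\varepsilon>0$,
$$\lim_{t\to\infty}\big\|\kappa kt\,P_{\varepsilon t}n(t)-\mathbf 1\big\|_1=0 .$$
This excludes domains on the diffusive scale and implies that $\rho(t)\sim1/(2\gamma kt)$. It also determines the structure at the scale of the distance between particles, as we show in Appendix B.

**Proposition 1.1.** *Assume that the system is well mixed. Let $B_t\subset\mathbb Z^d$ be finite sets with $|B_t|/(\kappa kt)\to b\in(0,\infty)$. Then the numbers of live particles of the $q$ species in $B_t$ at time $t$ converge in law to independent Poisson variables of mean $b$.*

### 1.3 Main results

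**Theorem 1.2 (Dimensions four and higher).** *Let $d\ge4$. For every $H$ and every $\alpha\in(0,1]$, the system is well mixed if and only if $d>4\lambda$.*

**Theorem 1.3 (Many species in dimension three).** *There is an absolute constant $q_0$ such that the mutual annihilation model on $\mathbb Z^3$ is well mixed for all $q\ge q_0$ and all $\alpha\in(0,1]$.*

**Theorem 1.4 (Low density in dimension three).** *Let $d=3$ and $\lambda<3/4$. There is $\alpha_0(H)>0$ such that the system is well mixed for $\alpha\le\alpha_0(H)$. Moreover, $2\gamma kt\rho(t)=1+O(t^{-c})$ for some $c>0$.*

**Remark 1 (Comparison with one species).** In the cases covered, the total density of the mutual annihilation model is asymptotically $q/(q-1)$ times that of single-species annihilating walks.

**Remark 2 (Cases left open).** For the mutual annihilation model with $q\ge3$ and $d\ge3$, the only case not settled here is $d=3$, $q<q_0$, $\alpha>\alpha_0$. We do not compute $q_0$. We prove nothing in dimension two, and we do not prove segregation in dimension three for non-bipartite graphs with $\lambda>3/4$.

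### 1.4 Tracers and free particles

Consider two finite systems whose common labels have the same species, priority and free path. A *discrepancy* is a label that is alive in exactly one of them.

**Lemma 1.5.** *One can start a tracer at each initial discrepancy in such a way that:*

1. *the tracers are independent simple random walks in the filtration of the construction;*
2. *at all times, the discrepancies are carried by distinct tracers;*
3. *a tracer keeps carrying a discrepancy until some label jumps to a site which then contains this tracer and another one.*

*Proof.* Suppose that label $b$ has just jumped to $y$. The reaction replaces the set $\mathcal L$ of live labels at $y$ by a set $G(\mathcal L)$, where $G(\mathcal L)=\mathcal L$ if $b\notin\mathcal L$. We claim that if $\mathcal L'=\mathcal L\cup\{e\}$ with $e\notin\mathcal L$, then $G(\mathcal L)$ and $G(\mathcal L')$ differ by exactly one label.

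- If $e=b$, then $G(\mathcal L)=\mathcal L$, and $G(\mathcal L')$ is $\mathcal L$ with one label added or removed.
- If $e\ne b$ and $b$ does not kill $e$, then $G(\mathcal L')=G(\mathcal L)\cup\{e\}$.
- If $b$ kills $e$, then $G(\mathcal L')=\mathcal L\setminus\{b\}$. The set $G(\mathcal L)$ is either $\mathcal L$, or $\mathcal L\setminus\{b,b'\}$ for some $b'$.

By the triangle inequality, a reaction never increases the number of discrepancies at $y$. We may therefore assign the new discrepancies injectively to the tracers that carried the old ones. A tracer follows the label that it carries, and follows an auxiliary independent walk once it has none. Distinct tracers follow distinct paths, chosen in an adapted way, which gives the first assertion. ∎

Adding one particle at $y$ thus creates a single discrepancy, which performs a random walk $Y^y$. The probability that $Y^y$ visits a given finite set before a given time is summable in $y$. Hence the finite systems converge almost surely along any exhaustion of $\mathbb Z^d$, to a limit that does not depend on the exhaustion. This defines the infinite system, whose law is invariant under translations and automorphisms of $H$. The same bound shows that restarting from the live particles at time $s$ reproduces the process. All counts are dominated by those of the free paths, so moment inequalities pass to the limit.

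Removing one particle at a time in the Efron–Stein inequality gives, for $s\le t$,
$$\operatorname{Var}\sum_xf(x)n_i(t,x)\le\|f\|_{\ell^2}^2,\qquad \mathbb E\operatorname{Var}\Big(\sum_xf(x)n_i(t,x)\Bigm|\mathcal F_s\Big)\le q\rho(s)\|f\|_{\ell^2}^2.\tag{1.1}$$

Call a random set of particles *$R$-regular* if, for $j\le4$ and all $x_1,\dots,x_j$, the expected number of $j$-tuples of distinct particles located at $(x_1,\dots,x_j)$ is at most $R^j$. The following facts hold for the live particles, and also for those of a single species.

- **(R1)** If they are $R$-regular at time $s$, they are $R$-regular at all later times.
- **(R2)** At time $t\ge s$, they are $\|P_{t-s}n(s)\|_4$-regular.
- **(R3)** If they are $R$-regular at time $t$, then $\|P_hn(t)\|_4\le C(R+h^{-d/2})$ for $h\ge1$, with $C$ universal.

The first two follow by letting the particles alive at time $s$ move freely. The third follows by expanding the fourth power and using $p_h\le Ch^{-d/2}$ for repeated particles.

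Finally, set
$$V(t)=\|P_tn_1(t)\|_4,\qquad V^*(t)=t^{-2}\Big(1+\sup_{s\le t}s^2V(s)\Big)\quad(t\ge1),\qquad V^*(0)=1 .$$
These functions are bounded, and $\rho\le V$. From time $2t$ on, each species is $V(t)$-regular and the whole system is $qV(t)$-regular.

## 2. The mean-field system

### 2.1 Definition and contraction

Let $\Phi_t$ be the flow, on nonnegative data, of the lattice system
$$\partial_tu_i=\Delta u_i-\kappa\,u_i(Au)_i .\tag{2.1}$$
For bounded data, the Feynman–Kac formula gives $0\le\Phi_ta\le P_ta$ componentwise, so solutions are global.

If $u,u'$ are two solutions and $g=(u+u')/2$, their difference $D$ satisfies
$$\partial_tD_i=\Delta D_i-\kappa(Ag)_iD_i-\kappa g_i(AD)_i.\tag{2.2}$$
Consider the *signed chain* on $\{\pm\}\times\{1,\dots,q\}$, which jumps from $(\pm,j)$ to $(\mp,i)$ at rate $\kappa A_{ij}g_i$. Without the Laplacian, (2.2) is the forward equation of this chain, restricted to measures that are odd in the sign. Its propagator therefore contracts $|\cdot|$.

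Let $X$ be a walk run backwards in time from $X_t=x$, with expectation $\mathbb E^X$. Let $U$ be the propagator from $s$ to $t$ with coefficients $g(v,X_v)$. The Feynman–Kac formula reads
$$D(t,x)=\mathbb E^X\big[U\,D(s,X_s)\big],\qquad\text{so that}\qquad|\Phi_ta-\Phi_ta'|\le P_t|a-a'|.\tag{2.3}$$
By truncation, the flow and these formulas extend to data of polynomial growth, and hence to integrable stationary fields. In particular, $\Phi_t$ contracts $\|\cdot\|_1$.

### 2.2 Approximation of the particle system

**Proposition 2.1.** *Assume that the system is $R$-regular at time $s$, with $R\le1$. Put $h=R^{-6/7}$ and $\tau=R^{-13/14}$. For $t\ge s+\tau$ and $h'\ge h$,*
$$\|P_{h'}n(t)-\Phi_{t-s}P_hn(s)\|_1\le CR^{15/14}\big(h'/h+R(t-s)\big).$$

*Proof.* We first show that for $t\ge s$ and $\theta\in[0,\tau]$,
$$\|P_hn(t+\theta)-\Phi_\theta P_hn(t)\|_1\le CR^{8/7}.\tag{2.4}$$
By (1.1), replacing $P_hn_i(t+\theta)(0)$ by its conditional expectation given $\mathcal F_t$ costs $C(Rh^{-3/2})^{1/2}=CR^{8/7}$.

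*The particle side.* Consider the free paths $X^b$ during $[t,t+\theta]$ of the particles alive at time $t$, and let $x_b$ be their starting points. Let $M_b$ count the particles of species adjacent to that of $b$ whose path meets $X^b$. If $b$ is killed, then $M_b\ge1$. Conversely, if $b$ meets such a particle and neither of them meets a third one, then $b$ is killed. Therefore
$$0\le M_b-\mathbb 1_{\{b\text{ killed}\}}\le\#\{(b',b''):\ b'\text{ meets }b,\ b''\text{ meets }b\text{ or }b'\},$$
where $b,b',b''$ are distinct.

Multiply by $p_h(X^b_{t+\theta})$, sum over $b$, and use regularity. If the three paths make $J,J',J''$ jumps, summing successively over $x_{b''}$, $x_{b'}$ and $x_b$ gives factors at most $2+J+J'+2J''$, $1+J+J'$ and $1$. The expectation is thus at most $CR^3\tau^2=CR^{8/7}$. Up to this error, the conditional expectation is
$$P_{\theta+h}n_i(t)(0)-\sum_{b,b'}\mathcal K(x_b,x_{b'}).\tag{2.5}$$
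Here $b$ has species $i$, $b'$ has a species adjacent to $i$, and, for independent walks $X,X'$ started from $x,y$,
$$\mathcal K(x,y)=\mathbb P(X\text{ and }X'\text{ meet by time }\theta,\ X_{\theta+h}=0).$$

*The mean-field side.* Let $a=P_hn(t)$. By (R3), $\|a\|_4\le CR$, and Duhamel's formula gives $\|\Phi_va-P_va\|_2\le CR^2v$. Replacing $\Phi_va$ by $P_va$ in the quadratic term of that formula therefore costs $CR^3\tau^2$ in $L^1$. The resulting expression for $(\Phi_\theta a)_i(0)$ is (2.5), with $\mathcal K$ replaced by
$$\mathcal K'(x,y)=\kappa\int_h^{\theta+h}\mathbb P(X_v=X'_v,\ X_{\theta+h}=0)\,dv .$$
Lemma A.1 gives $\|\mathcal K-\mathcal K'\|_{\ell^1}\le Ch$. By regularity, the two sums differ by at most $CR^2h=CR^{8/7}$ in $L^1$. This proves (2.4).

*Conclusion.* Split $[s,t]$ into at most $1+(t-s)/\tau$ steps. Since $\Phi$ is a contraction, the errors (2.4) add up, which proves the claim for $h'=h$.

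For $h'>h$, apply $P_{h'-h}$ and write $u(t)=\Phi_{t-s}P_hn(s)$. We have $\|u(t)-P_\tau u(t-\tau)\|_1\le CR^2\tau$. Hence
$$\|P_{h'-h}u(t)-u(t)\|_1\le C(R^2\tau+Rh'/\tau)\le CR^{15/14}h'/h.\qquad∎$$

**Corollary 2.2.** *Assume that $2q\limsup_t tV(t)<K<\infty$, and put $a(t)=P_{h(t)}n(t)$ with $h(t)=(t/K)^{6/7}$. Then $\limsup_t t\|a_i(t)\|_4\le CK/q$ with $C$ universal. Moreover, for fixed $N\ge1$ and $m<4$,*
$$\lim_{s\to\infty}s\,\|a(Ns)-\Phi_{(N-1)s}a(s)\|_m=0 .$$

*Proof.* At large times $t$, each species is $K/(qt)$-regular and the system is $K/t$-regular. The first claim is (R3). The second follows from Proposition 2.1 for $m=1$, and then by interpolation with $L^4$. ∎

When we use this corollary inside an integral over $[s,Ns]$, the $L^4$ bound justifies passing the limit superior through the integral.

## 3. A priori estimates

### 3.1 Bounds on the density

**Lemma 3.1.** *There is a universal $c>0$ such that $q\rho(t)\ge c/t$ for all large $t$.*

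*Proof.* We follow [BL91a, CRS18]. Start with the particles of a large cube $Q$ only. Build a second system by replacing the data at each site, independently with probability $\varepsilon/\alpha$, by an independent copy with a new label. The two systems have the same law, and there are on average $2\varepsilon$ tracers per site.

A site $x$ is resampled and occupied in the first system with probability $\varepsilon$. Given this, with a universal positive probability, its particle jumps before its replacement (if any) does, and before any other path jumps to $x$. Indeed, paths started elsewhere make on average at most $1/5$ jumps to $x$ before time $1/10$. After this first jump, the tracers started at $x$ never meet again with probability at least $\gamma$.

By the range bound, the tracer of this particle meets a tracer started at another site before time $t$ with probability at most $2\varepsilon(1+2t)$. By Lemma 1.5, the expected number of discrepancies at time $t$ is at least
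$$\big(c\varepsilon-2\varepsilon^2(1+2t)\big)|Q|.$$
It is at most twice the expected number of live particles, which is $(q\rho(t)+o(1))|Q|$ as $Q$ grows. Taking $\varepsilon=c'/t$ with $c'$ small proves the lemma. ∎

**Lemma 3.2.** *Let $S_1,S_2$ be sets of species such that each element of $S_1$ is adjacent to each element of $S_2$. Let $Q$ be a cube of side $\lceil\sqrt\tau\rceil$, and let $Z_l$ count the live particles in $Q$ at time $t$ with species in $S_l$. There are universal $c,C,\tau_0$ such that, for $\tau\ge\tau_0$,*
$$q\big(\rho(t)-\rho(t+2\tau)\big)\ge c\,|Q|^{-1}\,\mathbb E\min(Z_1,Z_2)-C/\tau .$$

*Proof.* Let $m=\lfloor\varepsilon\tau^{d/2-1}\rfloor$. Form $\lfloor\min(Z_1,Z_2)/m\rfloor$ disjoint groups, each with $m$ particles from each class. Within a group, join two particles of different classes if their free paths meet during $[t+\tau,t+2\tau]$.

The expected time that two such paths spend together in this interval is at least $c\tau^{1-d/2}$. Given that they meet, it is at most $1/\kappa$. So each edge is present with probability at least $c\tau^{1-d/2}$.

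Given one path with $J$ jumps, another one meets it in this interval with probability at most $C\tau^{-d/2}(1+J+\tau)$. Two given edges with a common endpoint are therefore both present with probability at most $C\tau^{2-d}$.

The expected number of isolated edges in a group is thus at least $cm^2\tau^{1-d/2}-Cm^3\tau^{2-d}$. This is at least $c'm$ if $\varepsilon$ is small and $\tau$ is large. Every edge has an endpoint that is dead at time $t+2\tau$. Finally, by translation invariance, the expected number of particles in $Q$ at time $t$ that die by time $t+2\tau$ is $q(\rho(t)-\rho(t+2\tau))|Q|$. ∎

### 3.2 Decorrelation relative to the current density

The error term in the next lemma is proportional to $V^*(s)$, rather than to the initial density. This will let us take $\ell$ independent of time.

**Lemma 3.3.** *There are universal $c,C$ with the following property. Let $s=0$ or $s\ge1$. Let $h,\ell\ge1$, $\bar s\ge\max(s,h)$ and $T\ge\ell^2\bar s$, and put*
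$$\nu=(\ell^2\bar s/T)^{3/2},\qquad\mathcal E=e^{-c\ell}\big(qV^*(s)+h^{-3/2}\big).$$
*If $F=\psi(P_hn(s))$ with $\psi:\mathbb R^q\to\mathbb R$ a $1$-Lipschitz function, then for $2\le m\le4$,*
$$\|P_TF-\mathbb EF\|_m\le C\big(\nu^{1/2}\|F\|_m+\mathcal E\big),\tag{3.1}$$
$$\|P_TF\|_m\le C\big(\|F\|_1+\nu^{1-1/m}\|F\|_m+\mathcal E\big).\tag{3.2}$$

*Proof.* Let $L=\lceil\ell\sqrt{\bar s}\rceil$ and $B=[-L,L]^d$. Build a second system by resampling all the data outside $B$, with new labels. For $j\le4$, let $f_j(t,x)$ be the supremum over $x_2,\dots,x_j$ of the expected number of $j$-tuples of distinct discrepancies at $(x,x_2,\dots,x_j)$ at time $t$. Then
$$f_j(t)\le P_{t-t'}f_j(t')\quad(t'\le t),\qquad f_j(t)\le\big(2qV(t/2)\big)^j,\qquad f_j(0)\le2^j\,\mathbb 1_{B^c}.$$
The first inequality is Lemma 1.5, restarted at time $t'$. The second is (R2) applied to the union of the two systems, which have the same law.

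Let $\delta(x)$ be the distance from $x$ to $B^c$. We claim that
$$f_j(s,x)\le C\big(qV^*(s)\big)^je^{-\delta(x)/(8\sqrt{\bar s})}.\tag{3.3}$$
This is clear if $s=0$ or $\delta(x)<\sqrt s$. Otherwise, set $s_l=4^{-l}s$ for $0\le l\le M$, where $s_M\in[1,4)$, and set $s_{M+1}=0$. By the definition of $V^*$,
$$f_j(s_l,\cdot)\le\big(8q\,16^lV^*(s)\big)^j\qquad(0\le l\le M+1).$$

Let $X_l$ be the position at time $s-s_l$ of a walk started from $x$. Then $f_j(s_l,X_l)$ is a submartingale in $l$. Stop it at the first $l$ for which $\delta(X_l)<(3/4)^l\delta(x)$. If there is no such $l$, then $X_{M+1}\in B$ and the final value is zero.

Stopping at $l$ requires a displacement of at least $\frac14(3/4)^{l-1}\delta(x)$ in a time at most $s_{l-1}$. Hence
$$f_j(s,x)\le C\big(qV^*(s)\big)^j\sum_{l\ge1}16^{4l}\exp\Big(-\frac{(3/2)^{l-1}\delta(x)}{4\sqrt s}\Big),$$
which gives (3.3).

Let $D(s)$ count the discrepancies at time $s$. Expanding the fourth power as in (R3) and using (3.3), we get $\|P_hD(s)(0)\|_{L^4}\le C\mathcal E$. Let $\tilde F(x)$ be the conditional expectation of $F(x)$ given the data in $x+B$. By Jensen's inequality, $\|F-\tilde F\|_4\le C\mathcal E$.

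The variables $\tilde F(x)$ are independent along each of the $(2L+1)^d$ cosets of $(2L+1)\mathbb Z^d$. Apply Rosenthal's inequality on each coset, and sum over the cosets with Hölder's inequality. Since $(2L+1)^{d(1-1/m)}\|p_T\|_{\ell^m}\le C\nu^{1-1/m}$, we obtain
$$\|P_TF-\mathbb EF\|_m\le C\big(\nu^{1/2}\|F\|_2+\nu^{1-1/m}\|F\|_m+\mathcal E\big).$$
This implies (3.1). It also implies (3.2), because interpolation gives $\nu^{1/2}\|F\|_2\le\|F\|_1+\nu^{1-1/m}\|F\|_m$. ∎

**Corollary 3.4.** *There are universal $\ell_0,C$ such that, with $N=(\ell_0+\log^2q)^{24}$ and as $s\to\infty$,*
$$Ns\,V(Ns)\le CN\,s\rho(s)+\tfrac14\,sV^*(s)+o(1).$$

*Proof.* By (R2) and (R3),
$$V(Ns)\le C\|P_{(N-2)s}P_sn_1(s)\|_4+C(Ns)^{-3/2}.$$
Apply (3.2) with $m=4$, $h=\bar s=s$ and $\ell=\ell_0+\log^2q$. After multiplication by $Ns$, the coefficient of $sV^*(s)$ is at most
$$CN\big(\nu^{3/4}+qe^{-c\ell}\big)\le C\big(\ell^{-3/4}+\ell^{24}e^{\sqrt\ell-c\ell}\big).$$
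This is at most $1/4$ when $\ell_0$ is large. ∎

We will combine this with the following implication, valid for fixed $N>1$ and $B$:
$$Ns\,V(Ns)\le B+\tfrac12\,sV^*(s)+o(1)\quad\Longrightarrow\quad\limsup_t tV(t)\le2B.\tag{3.4}$$
Indeed, $sV^*(s)\le1/s+\sup_{v\le s}vV(v)$, so the hypothesis first shows that $tV(t)$ is bounded. It then follows that $\limsup sV^*(s)\le\limsup sV(s)$.

## 4. Proof of Theorem 1.2

### 4.1 Reduction to a variance estimate

Let $d\ge4$. Apply Lemma 3.2 to two adjacent species, with $\tau=B/\rho(t)$ and $B$ large. By (1.1),
$$\mathbb E\min(Z_1,Z_2)\ge\rho(t)|Q|-2|Q|^{1/2},$$
and $|Q|^{-1/2}\le1/\tau$. Therefore $\rho\big(t+2B/\rho(t)\big)\le(1-c)\rho(t)$, and iteration gives $\rho(t)\le C/t$.

By Corollary 3.4 and (3.4), $tV(t)$ is bounded. We may thus use the field $a(t)$ of Corollary 2.2. To prove that the system is well mixed, it is enough to show that
$$t\,\|a(t)-\rho(t)\mathbf 1\|_1\to0.\tag{4.1}$$
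Indeed, (4.1), Corollary 2.2 and the contraction of $\Phi$ give, for fixed $N$,
$$\rho(Ns)=\frac{1}{1/\rho(s)+\kappa k(N-1)s}+o(1/s).$$
Since $1/\rho(s)\le Cs$ by Lemma 3.1, letting $s$ and then $N$ tend to infinity gives $\kappa kt\rho(t)\to1$. Finally, $P_{\varepsilon t}n(t)=P_{\varepsilon t-h(t)}a(t)$.

For $d\ge5$, (4.1) follows from (1.1), because $\|p_{h(t)}\|_{\ell^2}\le Ct^{-3d/14}$.

### 4.2 Bipartite graphs in dimension four

If $H$ is bipartite, let $\sigma_i=\pm1$ indicate the side of species $i$. Then $\sum_i\sigma_i=0$, and reactions preserve $\sigma\cdot n$. Hence
$$\mathbb E[P_t(\sigma\cdot n(t))(0)\mid\mathcal F_0]=P_{2t}(\sigma\cdot n(0))(0).$$
The right-hand side is a weighted sum of bounded i.i.d. symmetric variables. Its $L^1$ norm is at least $c\|p_{2t}\|_{\ell^2}\ge c/t$. So the system is not well mixed.

### 4.3 Non-bipartite graphs in dimension four

We first check that every species is present at a typical point.

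**Lemma 4.1.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $\limsup_t\mathbb P\big(t\,a_i(t,0)\le c_\varepsilon\big)\le\varepsilon$.*

*Proof.* The average of $a_i(s)$ over a centred cube of side $L\sqrt s$ has mean at least $c/s$. By (1.1), its variance is at most $CL^{-4}s^{-2}$. For large $L$, it follows that $P_sa_i(s)(0)\ge c_L/s$ with probability at least $1-\varepsilon/2$.

Let $u(t)=\Phi_{t-s}a(s)$, run $X$ backwards from $X_{2s}=0$, and put $I=\int_s^{2s}|u(t,X_t)|\,dt$. For any $B>0$, the Feynman–Kac formula gives
$$u_i(2s,0)\ge e^{-\kappa B}\Big(P_sa_i(s)(0)-B^{-1}\,\mathbb E^X[a_i(s,X_s)I]\Big).$$
By Cauchy–Schwarz, $\mathbb E\,\mathbb E^X[a_i(s,X_s)I]\le C/s$. For large $B$, the subtracted term is at most $c_L/(2s)$ with probability at least $1-\varepsilon/2$. Corollary 2.2 transfers the resulting lower bound to $a_i(2s,0)$. ∎

Fix $J$, and let $T=2^{J+1}s$ and $u(t)=\Phi_{t-s}a(s)$. Let $u^y$ be the same field computed after removing the particle labelled $y$. Writing $h=h(s)$ and $D^y=u-u^y$, Lemma 1.5 and (2.3) give
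$$|D^y(t,x)|\le p_{t-s+h}(x-Y^y_s).\tag{4.2}$$

Run an independent walk $X$ backwards from $X_T=0$. For $1\le j\le J$, split the block $[2^js,2^{j+1}s]$ into $2q$ equal intervals. Call the block *$\delta$-good* if:

- the integral of $|u(t,X_t)|$ over the block is at most $1/\delta$;
- for every $i$, the integral of $u_i(t,X_t)$ over each of the $2q$ intervals is at least $\delta$.

By stationarity, $u(t,X_t)$ has the law of $u(t,0)$. Lemma 4.1, Corollary 2.2 and Markov's inequality then show the following. For every $\varepsilon>0$ there is $\delta>0$, independent of $J$, such that for large $s$ each block is good with probability at least $1-\varepsilon$.

The coefficient $g=(u+u^y)/2$ in (2.2) satisfies $g\ge u/2$ and $|g|\le|u|+Ch^{-2}$. Note that $Th^{-2}\to0$. Since $H$ is connected and not bipartite, any two states of the signed chain are joined by a path of fewer than $2q$ steps.

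Over a good block, prescribe the $l$-th jump of such a path in the $l$-th interval, and no other jumps. This shows that all transition probabilities across the block are at least some $c(\delta)>0$. Odd measures have total mass zero, so the propagator across a good block contracts $|\cdot|$ by a factor $1-c(\delta)$.

Let $\Gamma$ be $1-c(\delta)$ raised to the number of good blocks. It does not depend on $y$. With probability at least $1-2\varepsilon$, at least half of the blocks are good, so
$$\mathbb E\Gamma^2\le2\varepsilon+(1-c(\delta))^J .$$

Put $\varphi_y(x)=p_{s+h}(x-Y^y_s)$. Bound one factor of $|D^y(T,0)|^2$ by (4.2), and the other by (2.3) between times $2s$ and $T$. This gives
$$|D^y(T,0)|^2\le CT^{-2}\,\mathbb E^X[\Gamma\varphi_y(X_{2s})].$$
For every $x$, Minkowski's inequality gives
$$\Big\|\sum_y\varphi_y(x)\Big\|_{L^2}\le\sum_y\big(Cs^{-2}p_{2s+h}(x-y)\big)^{1/2}\le C.$$
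By the Efron–Stein and Cauchy–Schwarz inequalities,
$$T^2\operatorname{Var}u_i(T,0)\le C\big(2\varepsilon+(1-c(\delta))^J\big)^{1/2},$$
where $C$ does not depend on $J$ or $\varepsilon$. Let $s\to\infty$ and use Corollary 2.2. Then let $J\to\infty$, and finally $\varepsilon\to0$. This proves (4.1), and hence Theorem 1.2. ∎

## 5. Proof of Theorem 1.3

In this section $d=3$, $H$ is complete and $q$ is large. All constants are universal, but the terms $o(1)$, which refer to large times, may depend on $q$ and $\alpha$.

### 5.1 No species dominates

In Lemma 3.2, take for $S_1$ and $S_2$ the odd and the even species up to $2\lfloor q/2\rfloor$. Let $Y_i$ count the live particles of species $i$ in $Q$ at a time $t\ge2s$. By regularity, $\|Y_i\|_{L^2}\le V(s)|Q|+1$. The differences $Y_{2l-1}-Y_{2l}$ are orthogonal, because exchanging two species preserves the law. Hence
$$\mathbb E\min(Z_1,Z_2)\ge\lfloor q/2\rfloor\rho(t)|Q|-\sqrt q\,\big(V(s)|Q|+1\big),$$
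and therefore
$$\rho(t+2\tau)\le(1-c)\rho(t)+C\big(q^{-1/2}V(s)+(q\tau)^{-1}+\tau^{-3/2}\big).$$

Iterate this $J=\lceil\log^2q\rceil$ times from $t=2s$, with $\tau=s/J$. Since $\rho(2s)\le V(s)$ and $(1-c)^J\le q^{-1/2}$, replacing $4s$ by $s$ gives
$$s\rho(s)\le Cq^{-1/2}\,sV^*(s)+Cq^{-1}\log^2q+o(1).$$
Insert this in Corollary 3.4. For large $q$, (3.4) yields
$$\limsup_t tV(t)\le Cq^{-1}\log^{50}q.$$

We can thus apply Corollary 2.2 with $K=\log^{52}q$. Put $\kappa'=\kappa(1-1/q)$ and
$$\zeta_m=\limsup_t t\,\|a_1(t)-a_2(t)\|_m,\qquad\chi_m=\limsup_t\big\|\kappa't\,|a(t)|-1\big\|_m .$$
Then $\zeta_4\le CK/q$ and $\chi_4\le CK$. The system is well mixed if $\zeta_1=\chi_1=0$.

From now on, $u(t)=\Phi_{t-s}a(s)$, and we write
$$w=|u|,\qquad y_i=u_i-w/q,\qquad z=u_1-u_2.$$
By symmetry, $\|y_i\|_2\le\|z\|_2$. We apply Lemma 3.3 with $h=h(s)$ and $\bar s=s$, so that $\limsup_s s\mathcal E\le Ke^{-c\ell}$.

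### 5.2 The total density

**Lemma 5.1.** *For $\ell$ larger than a universal constant and $L\ge\ell^2$,*
$$\chi_1\le C\Big(K^2\ell^2L^{-1/4}+L^{3/2}\big(Ke^{-c\ell}+q\zeta_2^2\big)\Big).$$

*Proof.* Let $N=L^{3/2}$ and $t=Ns$. Summing (2.1) over the species gives
$$\partial_tw=\Delta w-\kappa'w^2+\kappa\sum_iy_i^2 .$$
Let $\tilde w$ solve this equation without the last term, with $\tilde w(s)=w(s)$. This scalar flow preserves order and contracts $\|\cdot\|_1$. By comparison,
$$\tilde w\le w,\qquad\limsup_s t\,\mathbb E(w-\tilde w)(t)\le CNq\zeta_2^2,\qquad\kappa't\,\tilde w(t)\le\frac N{N-1}.$$
It therefore remains to bound $\mathbb E\tilde w(t)$ from below.

Let $F=\min(w(s),1/(Ls))$. We have $\mathbb Ew(s)\ge c/s$ by Lemma 3.1, and $\|w(s)\|_2\le CK/s$. The Paley–Zygmund inequality gives $\mathbb EF\ge c/(K^2Ls)$.

The solution started from $F$ stays below $1/(Ls)$, so $\tilde w(s+Ls)\ge e^{-\kappa'}P_{Ls}F$. Compare it from then on with the constant solution started from $w_0=e^{-\kappa'}\mathbb EF$. This gives
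$$\mathbb E\tilde w(t)\ge\frac{w_0}{1+\kappa'w_0t}-\|P_{Ls}F-\mathbb EF\|_1 .$$
By (3.1), with $\nu=(\ell^2/L)^{3/2}$,
$$\liminf_s\kappa't\,\mathbb E\tilde w(t)\ge1-CK^2L^{-1/2}-C\ell^{3/2}L^{-1/4}-CL^{3/2}Ke^{-c\ell}.$$
Together with the pointwise upper bound on $\tilde w$ and Corollary 2.2, this proves the lemma. ∎

### 5.3 The difference of two species

The field $z$ solves a linear equation with a nonnegative potential:
$$\partial_tz=\Delta z-\kappa(w-u_1-u_2)z.\tag{5.1}$$
Put $\zeta=\zeta_{7/2}$, and assume that $\zeta>0$. Let $\Lambda=\log(1/\zeta)$ and $\ell=\Lambda^2$. For large $q$ we have $\Lambda\ge\frac12\log q$, so that $K\le C\Lambda^{52}$ and $Ke^{-c\ell}\le\zeta^{10}$. We write $\lesssim$ for an inequality up to a factor $C\Lambda^C$.

**Comparison of norms.** By (5.1), $|z(Ns)|\le P_{(N-1)s}|z(s)|$. Using (3.2) with $m=7/2$, we obtain
$$\zeta\le CN\big(\zeta_1+(\ell^2/N)^{15/14}\zeta+\zeta^{10}\big).$$
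For $N=\Lambda^{100}$, the last two terms can be absorbed on the left. Thus
$$\zeta\lesssim\zeta_1.\tag{5.2}$$

**The potential is almost deterministic.** Since $q\zeta_2^2\le CK\zeta$, Lemma 5.1 with $L=\zeta^{-1/2}$ gives $\chi_1\lesssim\zeta^{1/8}$. By interpolation,
$$\chi_2\le\chi_1^{1/3}\chi_4^{2/3}\lesssim\zeta^{1/24}.$$
With $\theta=(q-2)/(q-1)$, the potential in (5.1) equals $\theta/t+W$, where
$$W=\frac\theta t(\kappa'tw-1)-\kappa(y_1+y_2).$$

**Averaging.** For $t=Ns$, Duhamel's formula gives
$$z(t)=N^{-\theta}P_{t-s}z(s)-\int_s^t(v/t)^\theta P_{t-v}\big(W(v)z(v)\big)\,dv .$$
Since $\mathbb Ez(s)=0$, we can apply (3.1) to the first term. We apply Cauchy–Schwarz to the second. As $1-\theta\le1/8$, we get
$$\zeta_1\le CN^{1/8}\Big((\ell^2/N)^{3/4}\zeta+\zeta^{10}+(\chi_2+\zeta)\,\zeta\log N\Big).$$
Choosing $N=\zeta^{-1/24}$ gives $\zeta_1\lesssim\zeta^{1+1/40}$.

With (5.2), this yields $1\le C\log^C(1/\zeta)\,\zeta^{1/40}$. This is impossible for large $q$, because $\zeta\le CK/q$. Hence $\zeta=0$. Lemma 5.1 with $\ell=\log^2L$ and $L\to\infty$ now gives $\chi_1=0$, which proves Theorem 1.3. ∎

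## 6. Proof of Theorem 1.4

### 6.1 The induction hypothesis

Let $d=3$ and $\lambda<3/4$. Put
$$\beta=\min\Big(\frac1{100},\ \frac{3/4-\lambda}2\Big),\qquad\eta=\frac\beta{20},\qquad\rho_0=\frac\alpha q,\qquad\rho_{j+1}=\rho_j^{1+\eta}.$$
Let $\bar u(t)=(\rho_0^{-1}+\kappa kt)^{-1}$, so that $\bar u\mathbf 1$ solves (2.1). Define $t_j$ by $\bar u(t_j)=\rho_j$, and set
$$R_j=\rho_j^{1-2\eta},\qquad h_j=R_j^{-6/7},\qquad a_j=P_{h_j}n(t_j).$$
We show by induction that, if $\alpha$ is small,
$$\text{the system is }R_j\text{-regular at time }t_j,\qquad\text{and}\qquad\|a_j-\rho_j\mathbf 1\|_4\le\rho_j^{1+\beta}.\tag{6.1}$$
In this section, constants do not depend on $\alpha$ or $j$.

Note that $h_j^{-3/2}\le\rho_j^{5/4}$. At time zero the system is $\alpha$-regular, and Rosenthal's inequality gives $\|a_0-\rho_0\mathbf 1\|_4\le C\rho_0^{9/8}$. This proves (6.1) for $j=0$.

### 6.2 The induction step

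Assume (6.1). Write $\rho=\rho_j$, $a=a_j$, $N=\rho^{-\eta}$ and
$$T=t_{j+1}-t_j=\frac{N-1}{\kappa k\rho}.$$
By (R2), the system is $(q+1)\rho$-regular at time $t_{j+1}$, and $(q+1)\rho\le R_{j+1}$. It remains to bound the fluctuations by $\rho_{j+1}^{1+\beta}=\rho^{1+\beta}N^{-1-\beta}$.

We use Lemma 3.3 with $\bar s=1/(\kappa k\rho)$ and $\ell=\log^2(1/\rho)$. We now write $\lesssim$ for an inequality up to a constant times a power of $\log(1/\rho)$. Then $\nu\lesssim N^{-3/2}$ and $\mathcal E\le\rho^{10}$.

**Large deviations of the data.** Let $\delta=\rho^{3\beta/4}=N^{-15}$. Obtain $\hat a$ by truncating each component of $a$ to the interval $[\rho(1-\delta),\rho(1+\delta)]$, and put $e=|a-\hat a|$. By (6.1), $\|e\|_4\le\rho^{1+\beta}$ and $\mathbb P(e(0)>0)\le\rho^\beta$. Hence $\|e\|_1\le\rho^{1+\beta}N^{-15}$. By (2.3) and (3.2),
$$\|\Phi_Ta-\Phi_T\hat a\|_4\le\|P_Te\|_4\lesssim\rho^{1+\beta}N^{-9/8}.\tag{6.2}$$

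**Small deviations of the data.** Write $\Phi_t\hat a=\bar u(t_j+t)(\mathbf 1+r(t))$. Then
$$\partial_tr_i=\Delta r_i-\kappa\bar u\,(1+r_i)(Ar)_i,\qquad\int_{t_j}^{t_{j+1}}\kappa k\bar u=\log N .$$
As long as $\sup|r_i|\le1$, Gronwall's lemma gives $\sup|r_i|\le\delta N^2$. Since $\delta N^2<1$, this holds on all of $[0,T]$. The linearised propagator has norm at most $N$ in the supremum norm, so
$$r(T)=N^{-A/k}P_Tr(0)+O(\delta^2N^5\log N).$$

By vertex-transitivity, $\mathbb Er(0)$ is a multiple of $\mathbf 1$, and $N^{-A/k}\mathbf 1=N^{-1}\mathbf 1$. The matrix $N^{-A/k}$ has norm at most $CN^\lambda$. Applying (3.1) to the centred part, and using $\delta^2N^5=\rho^\beta N^{-5}$, we obtain
$$\|\Phi_T\hat a-\rho_{j+1}\mathbf 1\|_4\lesssim\rho^{1+\beta}N^{-1}\big(N^{-1}+N^{\lambda-3/4}\big).\tag{6.3}$$

**Return to the particles.** Let $G=|a_{j+1}-\Phi_Ta|$. Proposition 2.1 gives $\|G\|_1\le C\rho^{15/14}N^6$.

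To pass to $L^4$, let $Z$ be the sum of $p_{h_{j+1}}(X^b_{t_{j+1}})$ over the free paths of the particles alive at time $t_j$. Then $|a_{j+1}(0)|\le Z$. With $T'=T+h_{j+1}-h_j$, the conditional mean of $Z$ given $\mathcal F_{t_j}$ is
$$\bar Z=P_{T'}|a|(0)\le2q\rho+P_{T'}e(0).$$
Rosenthal's inequality, applied conditionally, gives $\|Z-\bar Z\|_{L^4}\le C\rho^{9/8}$. We also have $|\Phi_Ta|\le2q\rho+P_Te$. At the origin, therefore,
$$G\le\min(G,4q\rho)+P_Te+P_{T'}e+|Z-\bar Z|.$$
Interpolating between $L^1$ and $L^\infty$ for the first term, we get
$$\|G\|_4\lesssim\rho^{1+1/56}N^{3/2}+\rho^{1+\beta}N^{-9/8}+\rho^{9/8}.\tag{6.4}$$

By the choice of $\beta$ and $\eta$, each term in (6.2)–(6.4) is smaller than $\rho^{1+\beta}N^{-1-\beta}$ by a fixed positive power of $\rho$. For small $\alpha$, this completes the induction.

### 6.3 Conclusion

Every large $t$ lies in some interval $[t_j+R_j^{-13/14},\,t_{j+1}+R_{j+1}^{-13/14}]$. For such $t$, Proposition 2.1, (6.1) and the contraction of $\Phi$ give
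$$\|P_{h_j}n(t)-\bar u(t)\mathbf 1\|_1\le C\rho_j^{1+\beta}\le C\bar u(t)^{1+\beta/2}.$$
Since $h_j=o(t)$, the system is well mixed. Taking expectations gives the error term in Theorem 1.4. ∎

## Appendix A. Meeting probabilities and collision times

**Lemma A.1.** *For $h\ge1$ and $\theta\ge0$, the kernels in the proof of Proposition 2.1 satisfy*
$$\|\mathcal K-\mathcal K'\|_{\ell^1(\mathbb Z^{2d})}\le C\big(h+\sqrt{\theta+h}\,\log(2+\theta+h)\big).$$

*Proof.* Put $T=\theta+h$, and let $\sigma$ be the first meeting time. Define the measure $\mu(dv)=\sum_y\mathbb P_{0,y}(\sigma\in dv)$. Then $\mu([0,v])$ is the expected range of the difference walk, which jumps at rate two. So $\mu$ is a unit mass at zero plus a density bounded by $2$.

Replacing $\{\sigma\le\theta\}$ by $\{\sigma\le T\}$ in $\mathcal K$ costs at most $2h$ in $\ell^1$. Starting the integral in $\mathcal K'$ at zero costs $\kappa h$. By the Markov property at $\sigma$ and translation invariance, the modified kernels differ in $\ell^1$ by at most $\int_{[0,T]}E(T-v)\,\mu(dv)$, where
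$$E(r)=\Big\|p_r-\kappa\int_0^r\sum_xp_v(x)^2\,p_{r-v}(\cdot-x)\,dv\Big\|_{\ell^1}.$$

We have $\kappa\int_0^\infty\sum_xp_v(x)^2\,dv=1$, and $\|p_r-p_{r-v}(\cdot-x)\|_{\ell^1}\le C(|x|+\sqrt v)/\sqrt r$. Moreover, $\sum_xp_v(x)^2(|x|+\sqrt v)\le C/(1+v)$. Therefore
$$E(r)\le\kappa\int_r^\infty p_{2v}(0)\,dv+\frac C{\sqrt r}\int_0^r\frac{dv}{1+v}\le\frac{C\log(2+r)}{\sqrt{1+r}}.$$
Integrating against $\mu$ proves the lemma. ∎

## Appendix B. Proof of Proposition 1.1

Fix $\varepsilon>0$ and put $s=t/(1+\varepsilon)$. Let the particles alive at time $s$ move freely until time $t$. Their counts in $B_t$ differ from the true counts with probability at most $q|B_t|(\rho(s)-\rho(t))$, which tends to $qb\varepsilon$.

Given $\mathcal F_s$, the free counts of the different species are independent sums of independent indicators. Each indicator has mean at most $C|B_t|(\varepsilon s)^{-d/2}$, which tends to zero. The conditional mean of the count of species $i$ is $\sum_{x\in B_t}P_{\varepsilon s}n_i(s)(x)$. Since the system is well mixed, this converges to $b(1+\varepsilon)$ in $L^1$.

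The free counts thus converge to independent Poisson variables of mean $b(1+\varepsilon)$. Letting $\varepsilon\to0$ concludes the proof. ∎
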